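\documentclass{amsart}
\usepackage{amssymb}

\title{Hexagon equations and Greenberg's generalized conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{q}[thm]{Question}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{cor}

\begin{document}
\begin{abstract}
We prove Greenberg's pseudo-nullity conjecture for $\Q(\mu_{p^n})$ for all odd primes $p<2^{31}$ and all $n\geqslant1$. For an arbitrary odd prime $p$ and all large $n$, we deduce it from Greenberg's conjecture for the real subfield, and hence from Vandiver's conjecture.
\end{abstract}
\maketitle
\tableofcontents

\setcounter{section}{-1}
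\section{Introduction}
Let $p$ be an odd prime. Each $\sigma\in\Gal(\bar\Q/\Q)$ gives a pair $(\chi(\sigma),f_\sigma)$, where $\chi$ is the cyclotomic character and $f_\sigma$ lies in the free pro-$p$ group $F_2^{(p)}$ \cite{Dr,Ih}. The pair satisfies Drinfel'd's pentagon and hexagon equations. Furusho \cite{F} showed that the former essentially implies the latter. Over $\Q_p$, the Lie algebra of the Galois image is now understood, by Brown's theorem \cite{Br}, and so is that of the Grothendieck-Teichm\"uller group, by the recent proof of the Deligne-Drinfel'd conjecture \cite{O,Wi}. Over $\Z_p$ the Galois image depends on class groups. Sharifi \cite{S02} found that, for irregular $p$, its structure is tied to a basic open problem of Iwasawa theory, Greenberg's generalized conjecture. This paper is about that conjecture.

We use the following notation. Put $K_n=\Q(\mu_{p^n})$ and $K=\bigcup K_n$. For an algebraic extension $L$ of $\Q$, let $X_L$ be the Galois group of its maximal unramified abelian pro-$p$ extension. The module $X=X_K$ is finitely generated over $\Z_p$ \cite{FW}. We write $\lambda$ for its rank and $X^\pm$ for its eigenspaces under complex conjugation. The {\it irregular indices} $k_1<\dots<k_r$ of $p$ are the even integers $k$ with $2\leqslant k\leqslant p-3$ for which $p$ divides the Bernoulli number $B_k$.

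For a number field $F$, let $\tilde F$ be the compositum of its $\Z_p$-extensions. {\it Greenberg's generalized conjecture} \cite[Conjecture 3.5]{G} asserts that $X_{\tilde F}$ is pseudo-null, that is, its annihilator in $\Z_p[[\Gal(\tilde F/F)]]$ has height at least $2$. For the real subfield of $K_n$ it reads
\begin{equation}\tag{G}\label{G}
X^+\text{ is finite.}
\end{equation}
Vandiver's conjecture for $p$ implies $X^+=0$, hence \eqref{G}. Our first theorem passes from the real subfield to $K_n$ itself.

\begin{thm}\label{main}
Assume \eqref{G}. Then $X_{\tilde K_n}$ is pseudo-null in each of the following cases.
\begin{enumerate}
\item[(i)] $2p^{n-1}\geqslant\lambda$.
\item[(ii)] $n\geqslant1$ is arbitrary, and $k_j>2+\binom{3j-4}{2}$ for every odd $j$ with $5\leqslant j\leqslant r$.
\end{enumerate}
\end{thm}

Case (i) covers all large $n$. The condition in (ii) is empty if $r\leqslant4$. In general it asks that $k_5>57$, $k_7>138$, $k_9>255$ and so on. With the published tables of irregular primes, we obtain the conjecture unconditionally for all odd $p<2^{31}$ and all $n$ (Corollary \ref{num}).

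The conjecture is trivial for regular $p$. McCallum \cite{Mc} proved it for $K_1$ when the $p$-class group has order $p$ and a condition on units holds. McCallum and Sharifi \cite{MS} related it to cup products of cyclotomic units. Sharifi \cite{S08} proved it for $K_1$ for all $p<1000$, using values of these products computed prime by prime.

We follow their approach, but we compute no cup product. By Fukaya-Kato \cite{FK} and Wake-Wang-Erickson \cite{WW}, \eqref{G} implies that the cup products span the relevant cohomology group. This is the deep input to our proof. What is needed, however, is that the products with {\it one} class should span, and this is not a formal consequence. We show that a generic class has this property. In case (ii) the reason is that the cup products satisfy the hexagon equations, whose solutions must have many non-zero coefficients.

The method also applies to the fields cut out by the elements $f_\sigma$. Let $\Omega_m$ be the field fixed by those $\sigma$ for which $\chi(\sigma)=1$ and $f_\sigma$ lies in the $(m+1)$-st term of the lower central series of $F_2^{(p)}$. It is Galois over $\Q$ and unramified outside $p$. The group $\Gal(\Omega_m/K)$ is a finitely generated torsion-free nilpotent pro-$p$ group \cite{Ih,S02}.

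\begin{thm}\label{tower}
Assume \eqref{G}. If $m\geqslant3$ and $m\geqslant1+(p-1)\lceil\lambda/2\rceil$, then $X_{\Omega_m}$ is a finitely generated torsion module over $\Z_p[[\Gal(\Omega_m/K)]]$.
\end{thm}

This is the non-commutative form of pseudo-nullity \cite{Ve}. We do not prove \eqref{G}, so for $p>2^{31}$ our results remain conditional.

In \S\ref{poly} we study the hexagon equations for polynomials and prove two statements on ranks of matrices. Theorem \ref{main} is proved in \S\ref{pf1}. Theorem \ref{tower} and the numerical consequences are in \S\ref{pf2}.

\section{Polynomial case}\label{poly}
Let $\kappa$ be a field of characteristic $p$. We consider homogeneous polynomials $Q(x,y)\in\kappa[x^2,y^2]$ of degree $w$, with $0<w<p$, subject to the hexagon equations (2- and 3-cycle relations) in commuting variables:
\begin{gather}
Q(x,y)+Q(y,x)=0,\label{two}\\
Q(x,y)+Q(y,z)+Q(z,x)=0\quad\text{for }x+y+z=0.\label{three}
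\end{gather}
These are also the equations of even period polynomials. The multiples of $x^w-y^w$ are solutions, and we call them {\it trivial}. By \eqref{two}, the number of monomials of a solution is even.

\begin{lem}\label{sparse}
If a non-trivial solution has $\rho$ monomials, then $w\leqslant\binom{3\rho-1}{2}$.
\end{lem}

\begin{proof}
We use the Wronskian argument of \cite{Vo,BM}. After subtracting a trivial solution, we may suppose that $Q\neq0$ is divisible by $xy$. Then \eqref{three} is a linear dependence among at most $3\rho$ forms $x^ay^b$, $y^az^b$, $z^ax^b$, with $a$ and $b$ positive and even. Take a minimal dependent subfamily $f_0,\dots,f_d$. We have $d\leqslant3\rho-1$.

The $f_i$ have no common factor. Indeed, suppose that $x$ divides all of them. Putting $x=1$ in the dependence gives $g(y)=h(1+y)$. Here $g$ and $h$ are even polynomials without constant term, not both zero. Then $g(y+2)=g(-y-2)=h(-1-y)=g(y)$. Since $\deg g<p$, the polynomial $g$ is constant. So $g=h=0$, a contradiction. The same argument applies to $y$ and $z$.

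Choose an affine coordinate in which the zeros of $x$, $y$, $z$ are finite. Each $f_i$ becomes a polynomial of degree $w$ with all its roots at these three points. By minimality, any $d$ of the $f_i$ form a basis of their span. So they have the same Wronskian $W$, up to a non-zero scalar. Compute $W$ with a basis of polynomials of distinct degrees. These degrees are less than $p$, so we get $W\neq0$ and $\deg W\leqslant dw-2\binom d2$.

At each of the three points $P$, compute $W$ by omitting an $f_i$ which does not vanish at $P$. This gives
$$\operatorname{ord}_PW\geqslant\sum\nolimits_{i=0}^d\operatorname{ord}_Pf_i-\tbinom d2.$$
Summing over $P$, we find $(d+1)w-3\binom d2\leqslant dw-2\binom d2$. Hence $w\leqslant\binom d2$.
\end{proof}

Let $I$ be the set of odd classes modulo $p-1$, represented by $1,3,\dots,p-2$. For a function $e:I\to\kappa$ and an even $k$ with $2<k<p$, put
\begin{equation}\label{Q}
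Q_{k,e}(x,y)=\sum_{\substack{1\leqslant i\leqslant k-1\\ i\text{ odd}}}\binom{k-2}{i-1}e(i)\,x^{i-1}y^{k-i-1}.
\end{equation}
The binomial coefficients are non-zero in $\kappa$.

\begin{thm}\label{rank1}
Let $h_1<\dots<h_m$ be even integers strictly between $2$ and $p$, with $h_j>2+\binom{3j-4}{2}$ for every odd $j\geqslant3$. For each $k\in\{h_1,\dots,h_m\}$, let $e_k:I\to\kappa$ be such that $Q_{k,e_k}$ is a non-trivial solution of \eqref{two} and \eqref{three}. Let $s_i$ $(i\in I)$ be variables. Then the rows of the matrix
$$\bigl(s_{k-l}\,e_k(k-l)\bigr)_{k\in\{h_1,\dots,h_m\},\ l\in I}$$
are linearly independent over $\kappa(s)$.
\end{thm}

\begin{proof}
Let $\rho_j$ be the number of monomials of the polynomial attached to $h_j$. We first claim that $\rho_j\geqslant j$. This is clear for $j\leqslant2$, and it follows from Lemma \ref{sparse} for odd $j\geqslant3$. For even $j\geqslant4$, the lemma and $h_j>h_{j-1}$ give $\rho_j>j-2$, and $\rho_j$ is even.

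If $i,l\in\{1,3,\dots,p-2\}$ and $i+l\equiv k$ modulo $p-1$, then $i+l$ is $k$ or $k+p-1$. Replace $s_i$ by $t^is_i$, multiply column $l$ by $t^l$ and row $k$ by $t^{-k}$, and put $t=0$. This cannot increase the rank. Row $k$ becomes $sA_k$, where $s$ is the row vector $(s_i)$ and
$$(A_k)_{il}=e_k(i)\ \text{ if }i+l=k\text{ in }\Z,\qquad (A_k)_{il}=0\ \text{ otherwise.}$$
It suffices to show that the vectors $sA_k$ are independent.

Suppose not, and take a minimal dependence $\sum_{k\in C}g_k\,sA_k=0$ with all $g_k\in\kappa(s)^\times$. Put $A=\sum_{k\in C}g_kA_k$. Differentiating with respect to $s_i$ shows that the $i$-th row of $A$ lies in the span of the $sA_k$ $(k\in C)$. Thus $\operatorname{rank}A\leqslant\#C-1$.

Let $h_j$ be the largest element of $C$, so that $j\geqslant\#C$. The entries of $A$ vanish for $i+l>h_j$, and exactly $\rho_j$ of those with $i+l=h_j$ are non-zero. The rows and columns through these $\rho_j$ entries form a triangular submatrix with non-zero determinant. So $\operatorname{rank}A\geqslant\rho_j\geqslant\#C$, a contradiction.
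\end{proof}

When there are many variables, the following simpler statement is enough.

\begin{lem}\label{rank2}
Let $M$ be a matrix with $m$ rows whose entries are scalar multiples of variables, over any field. Suppose that each variable occurs at most once in each row and at most once in each column. If every row has at least $m$ non-zero entries, then $M$ has rank $m$.
\end{lem}

\begin{proof}
We argue by induction, the case $m=0$ being empty. Choose a variable $s$ which occurs, say $d\geqslant1$ times. Delete the $d$ rows and $d$ columns containing it. What remains satisfies the hypothesis with $m-d$ in place of $m$, so it has a non-zero minor of size $m-d$. Up to a non-zero scalar, this minor is the coefficient of $s^d$ in a minor of $M$ of size $m$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf1}
We first reduce the problem to the rank of a matrix of cup products. Then we show that \S\ref{poly} applies to this matrix.

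Let $\mathcal G$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. We write $H^i(M)$ for its continuous cohomology. Since $\operatorname{cd}_p\mathcal G\leqslant2$, the functor $H^2$ is right exact on compact modules. For this and the other standard facts on Galois cohomology used below, see \cite{NSW}.

Call a field $L\supset K$ {\it admissible} if it is Galois over $\Q$ and unramified outside $p$, and $H_L=\Gal(L/K)$ is a finitely generated torsion-free nilpotent pro-$p$ group. Then $R_L=\Z_p[[H_L]]$ is a Noetherian domain. Put
$$Y_L=H^2\bigl(\Z_p[[\Gal(L/\Q)]]\bigr),$$
where $\mathcal G$ acts by left multiplication and $R_L$ by right multiplication. For a finitely generated $R_L$-module $A$, right exactness gives
\begin{equation}\label{base}
Y_L\otimes_{R_L}A=H^2\bigl(\Z_p[[\Gal(L/\Q)]]\otimes_{R_L}A\bigr).
\end{equation}
Let $D\subset H_L$ be a decomposition group of the unique prime of $K$ above $p$. Shapiro's lemma, Kummer theory and class field theory give an exact sequence of $R_L$-modules
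\begin{equation}\label{cft}
\Z_p[[H_L/D]]\to X_L\to Y_L(1)\to\Z_p[[H_L/D]]\to\Z_p.
\end{equation}
For $L=K$ it gives $X\cong Y_K(1)$, because the prime of $K_n$ above $p$ is principal. By \eqref{base} and Nakayama's lemma, $Y_L$ is finitely generated over $R_L$. Hence so is $X_L$.

\begin{lem}\label{lift}
Let $L\subset L'$ be admissible, with $L'\neq K$. If $Y_L$ is $R_L$-torsion, then $X_{L'}$ is $R_{L'}$-torsion.
\end{lem}

\begin{proof}
Put $N=\Gal(L'/L)$ and $R=R_{L'}$. We recall why a finitely generated $R$-module $M$ is torsion if its coinvariants $M_N$ are torsion over $\Z_p[[H_{L'}/N]]$ (cf.\ \cite{BH}).

If $N\neq1$, then $N$ meets the center of $H_{L'}$ in a non-zero free $\Z_p$-module. Let $z$ be a member of a basis of it. Roots are unique in a torsion-free nilpotent group, and $H_{L'}/N$ is torsion-free. Therefore $H_{L'}/z^{\Z_p}$ is torsion-free.

If $M$ is not torsion, there is a non-zero homomorphism $M\to R$. Dividing it by a power of $z-1$, we obtain a non-zero homomorphism from $M/(z-1)M$ to the domain $R/(z-1)R$. So $M/(z-1)M$ is not torsion over this domain. Induction on $\dim N$ proves the assertion.

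By \eqref{base} we have $(Y_{L'})_N=Y_L$, so $Y_{L'}$ is torsion. The module $\Z_p$ is also torsion, because $L'\neq K$. The sequence \eqref{cft} for $L'$ now shows first that $\Z_p[[H_{L'}/D]]$ is torsion, and then that $X_{L'}$ is.
\end{proof}

From now on we assume \eqref{G}. Put $\Gamma=\Gal(K/\Q)=\Z_p^\times$, and fix a topological generator $\gamma$. Let $\omega$ be the Teichm\"uller character. Let $E/\Q_p$ be a finite extension containing the values of the finitely many characters that will occur. Let $\cO$ be its ring of integers and $\kappa$ its residue field, and put $\Lambda=\cO[[\Gamma]]$.

Fix a generator $(\zeta_{p^n})_n$ of $\Z_p(1)$, and write $\zeta=\zeta_p$. The norm-compatible system $(1-\zeta_{p^n})_n$, twisted by the inverse of this generator, is a class $c\in H^1(\Lambda)$. A character $\alpha$ of $\Gamma$ gives a map $\Lambda\to\cO(\alpha)$, and we write $c_\alpha\in H^1(\cO(\alpha))$ for the image of $c$. If $\alpha$ reduces to $\omega^i$, then $c_\alpha$ reduces to
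$$\bar c_i=\Cor_{K_1/\Q}\bigl((1-\zeta)\otimes\zeta^{\otimes(i-1)}\bigr)\in H^1(\F_p(i)).$$

Put $Y=H^2(\Lambda)[1/p]$, a vector space of dimension $\lambda$. Let $\Psi$ be the set of eigencharacters of $\Gamma$ on $Y$, so that $\#\Psi\leqslant\lambda$. We have
$$Y/(\gamma-\psi(\gamma))Y=H^2(E(\psi))\cong\bigl(X\otimes E(\psi\chi^{-1})\bigr)_\Gamma.$$
By \eqref{G}, every $\psi\in\Psi$ is even. It is also well known that \eqref{G} makes $X^-$ pseudo-isomorphic to a cyclic module \cite[\S2.1]{WW}. So $H^2(E(\psi))$ is a line for $\psi\in\Psi$. Choose a surjective $\cO$-linear map $b_\psi:H^2(\cO(\psi))\to\cO$. For an odd character $\alpha$, put
$$e_\psi(\alpha)=b_\psi(c_\alpha\cup c_{\psi/\alpha})\in\cO.$$

Let $\cA$ be a finite set of odd characters. The classes $c_\alpha$ $(\alpha\in\cA)$ restrict to homomorphisms $\Gal(\bar\Q/K)\to\cO$. Let $L_\cA$ be the fixed field of their common kernel. It is admissible and abelian over $K$. Take variables $s_\alpha$ $(\alpha\in\cA)$. Define a matrix $M_\cA$, with rows $\psi\in\Psi$ and columns $\beta\in\Psi\cA^{-1}$, by
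$$(M_\cA)_{\psi\beta}=s_{\psi/\beta}\,e_\psi(\psi/\beta)\ \text{ if }\psi/\beta\in\cA,\qquad (M_\cA)_{\psi\beta}=0\ \text{ otherwise.}$$
The next lemma is a version in several variables of the cup product criterion of \cite{MS,S08}.

\begin{lem}\label{crit}
If the rows of $M_\cA$ are linearly independent over $E(s)$, then $Y_{L_\cA}$ is a torsion $R_{L_\cA}$-module.
\end{lem}

\begin{proof}
Write $L=L_\cA$ and $H=H_L$. Give the $s_\alpha$ values in $\cO$ for which the rows stay independent, and put $a=\sum s_\alpha c_\alpha:H\to\cO$. The rule $h\mapsto\exp(a(h)t)$ defines a homomorphism from the power series ring $R_L$ to $E[[t]]$. Modulo $t^2$ it has values in $\cO[t]/(t^2)$. Put
$$V=\Z_p[[\Gal(L/\Q)]]\otimes_{R_L}\cO[t]/(t^2).$$
There is an exact sequence $0\to\Lambda\xrightarrow{t}V\to\Lambda\to0$. Let $\partial:H^1(\Lambda)[1/p]\to Y$ be its connecting map.

It is enough to prove that $\partial$ is surjective. Indeed, $t$ then kills $H^2(V)[1/p]$. By \eqref{base}, this space is $M/t^2M$ for $M=Y_L\otimes_{R_L}E[[t]]$. Hence $tM=0$. So the fiber of $Y_L$ at the prime $\ker(R_L\to E[[t]])$ vanishes, and $Y_L$ is torsion.

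We compute $\partial$. Complex conjugation acts by $-1$ on $H$ and on $\cO(\alpha)$, so these modules have trivial $\Gamma$-cohomology. Therefore $\Gal(L/\Q)=H\rtimes\Gamma$, and $c_\alpha$ is represented by the cocycle $hg\mapsto c_\alpha(h)$ $(h\in H,\ g\in\Gamma)$. For $\delta\in\Gamma$, we have in $V$
$$hg\cdot([\delta]\otimes1)=[g\delta]\otimes\Bigl(1+t\sum\nolimits_\alpha s_\alpha\,\alpha(g\delta)^{-1}c_\alpha(h)\Bigr).$$
Let $\tau_\alpha$ be the automorphism of $\Lambda$ given by $[\delta]\mapsto\alpha(\delta)^{-1}[\delta]$. It defines a $\mathcal G$-map $\cO(\alpha)\otimes\Lambda\to\Lambda$. The formula above says that $\partial(y)=\sum s_\alpha\tau_\alpha(c_\alpha\cup y)$, up to a sign which we may ignore. For $f\in\Lambda[1/p]$ this gives
\begin{equation}\label{conn}
\partial(fc)=\sum\nolimits_\alpha s_\alpha\,\tau_\alpha(f)\,\tau_\alpha(c_\alpha\cup c).
\end{equation}
Let $Y'\subset Y$ be the subspace formed by these elements.

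Let $U$ be the unipotent part of $\gamma$ acting on $Y$. The $b_\psi$ identify $Y/(U-1)Y$ with $E^\Psi$. Since $\psi\circ\tau_\alpha=\psi/\alpha$, the $\psi$-coordinate of \eqref{conn} is $\sum_\beta(M_\cA)_{\psi\beta}\,\beta(f)$. The values $\beta(f)$ can be prescribed arbitrarily. Hence $Y'+(U-1)Y=Y$.

Finally, choose $P\in E[T]$ with $P\equiv T/\beta(\gamma)$ modulo $(T-\beta(\gamma))^\lambda$ for every column $\beta$. For each $\alpha\in\cA$, the element $\tau_\alpha(P(\gamma))=P(\gamma/\alpha(\gamma))$ acts as $\gamma/\psi(\gamma)$ on the generalized $\psi$-eigenspace of $Y$. So it acts as $U$ on $Y$. Replacing $f$ by $P(\gamma)f$ in \eqref{conn} shows that $Y'$ is stable under $U$. As $U-1$ is nilpotent, $Y'=Y$.
\end{proof}

We now state what we use about cup products. The homology of $X_1(p)$ relative to the cusps is generated by the Manin symbols $[u:v]$, for $(u,v)\in\F_p^2\setminus\{0\}$. The defining relations are
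\begin{equation}\label{manin}
[u:v]=-[v:-u],\qquad [u:v]=[u:u+v]+[u+v:v].
\end{equation}
For a prime $q\neq p$ we have $\langle q\rangle[u:v]=[qu:qv]$. The operator $T_q$ acts through a sum of integral linear substitutions of determinant $q$ \cite{Me}. The symbols with $uv\neq0$ generate a subgroup containing $H_1(X_1(p),\Z)$. On this subgroup Busuioc \cite{Bu} and Sharifi \cite{S11} defined, for even $k$, the map
$$\varpi_k:[u:v]\longmapsto\Cor_{K_1/\Q}\Bigl(\bigl((1-\zeta^u)\cup(1-\zeta^v)\bigr)\otimes\zeta^{\otimes(k-2)}\Bigr)\in H^2(\F_p(k)).$$
Its value is antisymmetric in $u,v$ and even in each of them.

\begin{thm}[Fukaya-Kato, Wake-Wang-Erickson]\label{input}
Let $p\geqslant5$, and restrict $\varpi_k$ to $H_1(X_1(p),\Z)$.
\begin{enumerate}
\item[(a)] It vanishes on the image of $T_q-q-\langle q\rangle$, for every prime $q\neq p$.
\item[(b)] If \eqref{G} holds, it is surjective.
\end{enumerate}
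\end{thm}

Part (a) is \cite[Theorem 5.2.3]{FK}; see also \cite[Theorem 4.3.7]{SV}. In \cite{S11,FK} the Manin symbols are composed with the Atkin-Lehner involution, which turns the operator into $T_q-1-q\langle q\rangle$ up to a diamond operator.

Part (b) comes from \cite[Corollary C]{WW} with tame level $1$. That corollary says that, under \eqref{G}, the inverse limit of the cup product maps at the levels $p^n$ sends the Eisenstein part of $\varprojlim H_1(X_1(p^n),\Z_p)$ onto $X^-(1)$, eigenspace by eigenspace. The two eigenspaces of $X^-$ excluded there, those of $\omega^{\pm1}$, are zero. Since corestriction is surjective on $H^2$, we get (b).

Let $\psi\in\Psi$ reduce to $\omega^k$. Then $b_\psi$ reduces to a non-zero linear form $\bar b_\psi$ on $H^2(\F_p(k))\otimes\kappa$. By Herbrand's theorem we can take $k$ to be an irregular index. In particular $12\leqslant k\leqslant p-3$. If $\alpha$ reduces to $\omega^i$, then $e_\psi(\alpha)$ reduces to
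$$\bar e_\psi(i)=\bar b_\psi(\bar c_i\cup\bar c_{k-i}).$$

\begin{lem}\label{hex}
The polynomial $Q=Q_{k,\bar e_\psi}$ of \eqref{Q} is a non-trivial solution of \eqref{two} and \eqref{three}. In particular $\bar e_\psi(i)\neq0$ for at least two classes $i\in I$.
\end{lem}

\begin{proof}
Put $w=k-2$. Define $\phi(u,v)=\bar b_\psi(\varpi_k[u:v])$ for $uv\neq0$, and $\phi(u,v)=0$ otherwise. This function is antisymmetric and even in each variable. It satisfies \eqref{manin}; the cases with $uv(u+v)=0$ follow from $\phi(u,\pm u)=0$. Corestriction is Galois invariant, so $\phi(tu,tv)=t^{-w}\phi(u,v)$ for $t\in\F_p^\times$.

The restriction of $\bar c_i$ to $K_1$ is $\sum_uu^{i-1}(1-\zeta^u)\otimes\zeta^{\otimes(i-1)}$. Restriction followed by corestriction is multiplication by $p-1$. Therefore
\begin{equation}\label{moment}
Q(x,y)=-\sum\nolimits_{u,v}\phi(u,v)(ux+vy)^w.
\end{equation}
Antisymmetry gives \eqref{two}. The second relation in \eqref{manin} gives
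$$Q(x,y)=Q(x-y,y)+Q(x,y-x).$$
Replacing $y$ by $-y$ and using evenness, we obtain \eqref{three}.

Suppose that $Q$ is trivial. Define $\phi_0(u,0)=u^{-w}$, $\phi_0(0,v)=-v^{-w}$, and $\phi_0(u,v)=0$ for $uv\neq0$. This function satisfies \eqref{manin}, and the right side of \eqref{moment} for $\phi_0$ is $x^w-y^w$. So the right side of \eqref{moment} vanishes for some $\phi'\in\phi+\kappa\phi_0$.

The spaces of homogeneous functions of degrees $w$ and $-w$ on $\F_p^2\setminus\{0\}$ have dimension $p+1$, and they are dual under summation. Put $w'=p-1-w$. A form of degree $p-1$ sums to zero over $\F_p^2$. By counting dimensions, the orthogonal complement of the polynomials of degree $w$ is thus the space of polynomials of degree $w'$. Hence $\phi'$ lies in the space $\mathcal P$ of homogeneous polynomials of degree $w'$ satisfying \eqref{manin}.

The space $\mathcal P$ is stable under the $T_q$. It is the space of modular symbols over $\kappa$ of level $1$ and weight $w'+2$. On $H_1(X_1(p),\Z)$, the linear form $\phi'$ agrees with $\bar b_\psi\circ\varpi_k$. By Theorem \ref{input}, this restriction is non-zero, and $T_q$ acts on it by $q+q^{w'}$. So this system of eigenvalues occurs in $\mathcal P$. It therefore comes from a modular form of level $1$ and weight $w'+2<p$ \cite[\S2]{AS}.

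The semisimple mod $p$ Galois representation of this form is $\omega\oplus\omega^{w'}$. But a reducible representation attached to an eigenform of level $1$ and weight less than $p$ has a constituent unramified at $p$. This is clear for Eisenstein series. For cusp forms it follows from the theorems of Deligne and Fontaine \cite[Theorems 2.5 and 2.6]{E}. Since $0<w'<p-1$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (i), let $\cA$ be the set of odd characters of $(\Z/p^n\Z)^\times$. Each odd power of $\omega$ is the reduction of $p^{n-1}$ of them. By Lemma \ref{hex}, each row of $M_\cA$ has at least $2p^{n-1}\geqslant\#\Psi$ non-zero entries. So the rows are independent, by Lemma \ref{rank2}.

In case (ii), let $\cA=\{\omega^i\}_{i\in I}$. Group the rows and columns by their restriction to $1+p\Z_p$. This makes $M_\cA$ block diagonal. In one block the rows are $\theta\omega^k$ and the columns are $\theta\omega^l$ $(l\in I)$. Here $\theta$ is a fixed character trivial on $\mu_{p-1}$, and $k$ runs over some irregular indices $h_1<\dots<h_m$. We have $h_j\geqslant k_j$ and $k_1\geqslant12$, so the inequalities of Theorem \ref{rank1} hold, including the one for $j=3$. By Lemma \ref{hex}, that theorem applies to the reduction of the block. Again the rows of $M_\cA$ are independent.

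In both cases $Y_{L_\cA}$ is torsion, by Lemma \ref{crit}. The group $\Gal(K/K_n)$ acts trivially on $H_{L_\cA}$. So $\Gal(L_\cA/K_n)\cong H_{L_\cA}\times\Z_p$, and $L_\cA\subset\tilde K_n$. The field $\tilde K_n$ is admissible, and it differs from $K$ because $K_n$ is imaginary. By Lemma \ref{lift}, $X_{\tilde K_n}$ is a finitely generated torsion module over $R=R_{\tilde K_n}$.

Write $\Z_p[[\Gal(\tilde K_n/K_n)]]=R[[T]]$. The module $X_{\tilde K_n}$ is killed by a non-zero element of $R$ and by a monic polynomial in $R[T]$. These have no common prime factor in $R[[T]]$. Hence $X_{\tilde K_n}$ is pseudo-null.
\end{proof}

\begin{rem}\label{five}
The inequalities in (ii) were used only within one block. So under \eqref{G}, the conjecture holds for all $K_n$ unless five different $\Gal(K_1/\Q)$-eigenspaces of $X\otimes\bar\Q_p$ share an eigencharacter of $\Gal(K/K_1)$.
\end{rem}

\section{Proof of Theorem \ref{tower}}\label{pf2}
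We now apply Lemma \ref{crit} to powers of the cyclotomic character. Then we turn to the unconditional consequences of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{tower}]
Let $\cA$ consist of the $\chi^i$ with $i$ odd and $3\leqslant i\leqslant m$. The restriction of $c_{\chi^i}$ to $\Gal(\bar\Q/K)$ is the $i$-th Soul\'e character, which is non-zero. Up to a non-zero constant, its value at $\sigma$ is a coefficient of degree $i$ of $\log f_\sigma$ \cite[\S6]{Ih}. Thus $K\neq L_\cA\subset\Omega_m$.

Every class in $I$ contains at least $\lceil\lambda/2\rceil$ of our exponents $i$. By Lemma \ref{hex}, each row of $M_\cA$ has at least $\lambda$ non-zero entries. Lemmas \ref{rank2}, \ref{crit} and \ref{lift} finish the proof.
\end{proof}

\begin{cor}\label{num}
Greenberg's generalized conjecture holds for $\Q(\mu_{p^n})$ at $p$, for every odd prime $p<2^{31}$ and every $n\geqslant1$.
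\end{cor}

\begin{proof}
We quote published computations, which we have not repeated. For these primes, Hart, Harvey and Ong \cite{HHO} verified Vandiver's conjecture and found $r\leqslant9$. The only one with $r=9$ is $1767218027$, and it has $k_9>255$. The factorizations of the Bernoulli numerators \cite{Wa} show that no prime has five irregular indices at most $138$. So $k_5>57$ and $k_7>138$ whenever these indices exist. Case (ii) of Theorem \ref{main} applies.
\end{proof}

This has consequences for the Galois group unramified outside $p$, and for its image in the pro-$p$ Grothendieck-Teichm\"uller group.

\begin{cor}
Let $p<2^{31}$ be an odd prime.
\begin{enumerate}
\item[(a)] The Galois group of the maximal abelian pro-$p$ extension of $\tilde K_1$ unramified outside $p$ is torsion-free over $\Z_p[[\Gal(\tilde K_1/K_1)]]$.
\item[(b)] The $\Z_p$-Lie algebra $\bigoplus_m\Gal(\Omega_m/\Omega_{m-1})$ is generated by the Soul\'e elements $\sigma_3,\sigma_5,\dots$ if and only if $p$ is regular.
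\end{enumerate}
\end{cor}

\begin{proof}
Statement (a) is equivalent to the conjecture for $K_1$ \cite{Mc,LN}. In \cite[Theorems 1 and 3]{S02}, statement (b) is deduced from that conjecture together with Deligne's conjecture that the Lie algebra becomes free on the $\sigma_m$ over $\Q_p$. The latter holds by \cite{HM,Br}.
\end{proof}

A cup product of two odd classes is even, so the products used above cannot detect $X^+$. The next terms in the expansion in $t$ of Lemma \ref{crit} are triple Massey products, and these have the right parity.

\begin{q}
Can triple Massey products of cyclotomic units replace the hypothesis \eqref{G} in Theorems \ref{main} and \ref{tower}?
\end{q}

\end{document}
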